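# The possible values of categorical entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any field, the real numbers that occur as categorical entropies of endofunctors of smooth and proper dg categories are exactly the non-negative upper semicomputable numbers. In particular, the conjecture that the exponential of the entropy is an algebraic integer is false. It also fails for invertible geometric systems. We construct a product of three Dehn twists on a Weinstein manifold, and a derived autoequivalence of a smooth projective variety, whose entropy is the logarithm of an explicit transcendental number.

## 1. Introduction

Let $F$ be an exact endofunctor of a triangulated category with split-generator $G$. Let $\delta(G,Y)$ be the least number of shifts of $G$ needed to build, by cones, an object having $Y$ as a summand. Dimitrov, Haiden, Katzarkov and Kontsevich [DHKK] defined the categorical entropy
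$$h(F)=\lim_{n\to\infty}\tfrac1n\log\delta(G,F^nG)=\inf_n\tfrac1n\log\delta(G,F^nG)\in\{-\infty\}\cup[0,\infty).$$
It is the value at $t=0$ of their entropy function $h_t$. A dg category is *saturated* if it is the category of perfect modules over a smooth and proper dg algebra. Its endofunctors are always understood to be given by bimodules.

### Previous results

The algebraicity problem for entropy was raised in [DHKK, §4.1] and has two forms. The first asks whether the points $(e^t,e^{h_t})$ lie on an algebraic curve. The second is the conjecture that $e^{h(F)}$ is an algebraic integer for every endofunctor of a saturated category; see Wu–Xu [WX].

The number $e^{h}$ is known to be an algebraic integer for:

- pseudo-Anosov maps of surfaces [DHKK];
- surjective endomorphisms of smooth complex projective varieties [KT];
- derived autoequivalences of complex abelian varieties [Y, F2];
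- products of Dehn twists of Penner type, by Bae–Choa–Jeong–Karabas–Lee [BCJKL].

Entropy can exceed the logarithmic spectral radius on the numerical Grothendieck group [F1, BCJKL], but the values computed in those examples are again logarithms of algebraic integers. Recently Fan [F2] answered the first form of the problem negatively, using entropy functions of irrational slope. In his examples $e^{h_0}$ is the spectral radius of an integer matrix. To our knowledge, the second form has remained open.

### New results

A real number is *upper semicomputable* if it is the infimum of a computable sequence of rationals. Its negative is then *lower semicomputable*. A *directed algebra* is the quotient of the path algebra of a finite acyclic quiver by an admissible ideal.

**Theorem A.** Let $k$ be any field and $\eta\in\mathbb R$. The following are equivalent.

1. $\eta$ is the entropy of an endofunctor of a saturated dg category over $k$.
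2. $\eta$ is the entropy of a bounded complex of finite-dimensional bimodules over a directed $k$-algebra.
3. $\eta$ is the entropy of a Fourier–Mukai endofunctor of a smooth projective rational variety over $k$.
4. $\eta\ge0$ and $\eta$ is upper semicomputable.

Thus $1$, $\pi$ and $\log(3/2)$ are entropies, and so are some uncomputable numbers. This is the same class that Hochman and Meyerovitch [HM] found for multidimensional shifts of finite type. The construction has a further consequence.

**Theorem B.** Over a prime field, no algorithm decides whether a given bimodule complex over a directed algebra has entropy zero. No algorithm decides whether a given finite-dimensional algebra has finite global dimension.

The functors constructed for Theorem A are not invertible, and we do not classify the entropies of autoequivalences. We do show that algebraicity fails for them. Put
$$\Theta(z)=2\prod_{l\ge1}(1-z^l)^8-1-40z-40z^2-z^3 .$$
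This function is decreasing on $[0,1)$ and has a unique zero $q$ there, with $1/q\approx56.001$.

**Theorem C.** The number $q$ is transcendental. Over a field of characteristic zero, each of the following has entropy $\log q^{-3}$.

1. A product of three Dehn twists on a certain 2-connected Weinstein manifold of dimension 42, acting on the wrapped Fukaya category.
2. A product of three spherical twists on the derived category of a certain smooth projective rational variety.

By [BCJKL, Theorem 1.2], the symplectomorphism in (1) has the same entropy on the partially wrapped Fukaya categories. Theorem C shows that their computation of entropy by an integer matrix cannot extend to general products of Dehn twists, whatever matrix is used. It is a symplectic counterpart of the transcendental dynamical degree of Bell–Diller–Jonsson [BDJ].

### Methods and credit

For Theorem A we build a directed algebra whose derived category contains, up to multiplicity, several copies of itself as retracts. That category then serves as the stack of a machine.

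We use the Neeman–Ranicki–Schofield encoding of finitely presented algebras by directed ones [NRS], and Thomason's device of lifting $Y\oplus Y[1]$ through a localization [Th]. As we understand it, a lifting of this kind also underlies the recent counterexample to the little finitistic dimension conjecture [OAI]. We claim no novelty for that step and use no result of that paper. The new ingredients are the self-embedding and the exact computation of entropy.

Theorem C uses methods from the theory of irrational Poincaré series, due to Gulliksen, Löfwall, Anick and Bøgvad [Gu, Lö, An, Bø].

### Conventions

For a complex $X$, write $|X|=\sum_i\dim H^i(X)$. Over a directed algebra we identify bimodule complexes with functors and write derived tensor products by juxtaposition. In a saturated category, [DHKK, Theorem 2.6] gives
$$h(F)=\lim\tfrac1n\log|\mathrm{RHom}(G,F^nG)|. \tag{1}$$
For a directed algebra this reads $h(F)=\lim\frac1n\log|F^n|$.

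Let $S\ltimes N$ be the trivial square-zero extension of an algebra $S$ by a bimodule $N$. Let $Y$ and $Y'$ be right and left $S$-modules. Splitting the bar complex according to the number of letters from $N$ gives the standard formula
$$Y\otimes^L_{S\ltimes N}Y'\simeq\bigoplus_{r\ge0}Y\otimes_S^LN^{\otimes^L_Sr}\otimes_S^LY'[r]. \tag{2}$$

We also use Orlov's theorem [Or, Theorem 5.8]: the derived category of a directed algebra embeds, by a dg functor, as an admissible subcategory of the derived category of an iterated projective bundle.

## 2. A stack inside a derived category

**Theorem 2.1.** For every non-empty finite set $\Gamma$ there are a directed algebra $A\neq0$, an integer $D=3\cdot8^m$, and bounded complexes of finite-dimensional $A$-bimodules $P_\gamma,Q_\gamma$ for $\gamma\in\Gamma$, with the following properties. Each $P_\gamma$ is a bimodule that is free of rank $D$ on the right, and
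$$Q_\gamma P_{\gamma'}\simeq\begin{cases}A\oplus A[1]&\gamma=\gamma',\\0&\gamma\ne\gamma'.\end{cases}$$

*Proof.* **Step 1: a short presentation that encodes long ones.** Let
$$\mathcal F=\{x_1-x_2,\quad x_1-x_3,\quad x_1-1,\quad x_1+x_2-x_3,\quad x_1x_2-x_3\}.$$
Call an algebra *$n$-elementary* if it has a presentation with generators $b_1,\dots,b_n$ and relations of the form $f(b_i,b_j,b_l)=0$ with $f\in\mathcal F$.

Put $n=2^m$, $N=n^3$, and $\mathsf M=M_n(k)^{\otimes3}=M_N(k)$. Let $U$ be generated by the unital subalgebra $\mathsf M$ and by elements $X_1,X_2,X_3$ and $\epsilon_f$ for $f\in\mathcal F$, subject to these relations:

- $X_s$ commutes with the diagonal matrices in the $s$-th factor of $\mathsf M$, and with the whole of the other two factors;
- $\epsilon_f\,f(X_1,X_2,X_3)=0$.

Write $\mathsf M=M_2(k)^{\otimes3m}$, generate it by the matrix units of these $3m$ factors, and add a generator for $X_1X_2$. This presents $U$ with generators $u_1,\dots,u_g$, where $g=O(m)$, and with $O(m^2)$ relations. With $u_0=1$, each relation is a signed sum of at most three terms $u_iu_j$.

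We have $U=M_N(U')$, where $U'$ is the centralizer of $\mathsf M$. Index rows and columns by triples $(i,j,l)\in\{1,\dots,n\}^3$. Then $X_1,X_2,X_3$ are diagonal, with entries of the form $x_{1,i},x_{2,j},x_{3,l}$ respectively. If $\epsilon_{f,ijl}$ denotes a diagonal entry of $\epsilon_f$, then
$$\epsilon_{f,ijl}\,f(x_{1,i},x_{2,j},x_{3,l})=0\quad\text{in }U'. \tag{3}$$

For an $n$-elementary algebra $B$, define $\theta:U\to M_N(B)$ as follows. It is the identity on $\mathsf M$ and sends $x_{s,i}$ to $b_i$. It sends $\epsilon_f$ to the diagonal matrix whose $(i,j,l)$ entry is $1$ if $f(b_i,b_j,b_l)=0$, and $0$ otherwise. The relations of $U$ are respected. Let $\theta':U'\to B$ be the induced map.

*Claim.* Suppose $\theta'$ factors as $U'\to\mathcal R\xrightarrow{\pi}B$, and every element of $\mathcal R$ with invertible image is invertible. Then $\pi$ has a section that is an algebra homomorphism.

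Indeed, whenever $f(b_i,b_j,b_l)=0$, the element $\epsilon_{f,ijl}$ is invertible in $\mathcal R$. By (3), $f(x_{1,i},x_{2,j},x_{3,l})=0$ in $\mathcal R$. Taking $i=j=l$ shows that $x_{1,i}=x_{2,i}=x_{3,i}$ there. Hence $b_i\mapsto x_{1,i}$ respects the relations of $B$ and defines a section.

**Step 2: self-reference.** Let $A$ have vertices $0,1,2$, arrows $a_0,\dots,a_g:0\to1$, and arrows $c_0,\dots,c_g:1\to2$. Paths compose like functions. Impose $c_0a_i=c_ia_0$, and impose $\sum\pm c_ia_j=0$ for each defining relation $\sum\pm u_iu_j=0$ of $U$.

The product algebra $B=A^\Gamma$ has a presentation with $O(m)$ generators and $O(m^2)$ relations of bounded length with coefficients $\pm1$. The constants depend only on $\Gamma$. Name every monomial and partial sum in these relations by a new generator, and pad with generators equal to $1$. This shows that $B$ is $n$-elementary as soon as $n\ge c_\Gamma m^2$. **Fix $m$ with $2^m\ge c_\Gamma m^2$.** Step 1 now applies to this $B$.

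Place the right module $B^N$ at each vertex, and let both $a_i$ and $c_i$ act by $\theta(u_i)$. This defines an $A$–$B$-bimodule $P$, free of rank $D=3N$ over $B$. Decomposing along $B=A^\Gamma$ gives $P=\bigoplus_\gamma P_\gamma$.

**Step 3: lifting the free module.** For $C=k$ or $C=A$, let $\mathcal T_C$ be the bounded derived category of finite-dimensional $C$–$A$-bimodules. The functor $\rho=-\otimes^L_AP$ maps it to the corresponding category of $C$–$B$-bimodules. Let $\overline{\mathcal T}_C$ be the idempotent completion of $\mathcal T_C/\ker\rho$. It is triangulated [BS], and $\rho$ extends to an exact functor on it. We need two facts.

(a) For $Y\in\overline{\mathcal T}_C$, the object $Y\oplus Y[1]$ comes from $\mathcal T_C$. Indeed, if $Y$ is the image of an idempotent $e$, then $Y\oplus Y[1]$ is the cone of $1-e$.

(b) By (a), $\rho$ kills no non-zero object of $\overline{\mathcal T}_C$. Taking cones shows that it reflects isomorphisms.

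Consider the projective right modules $e_vA$ as objects of $\overline{\mathcal T}_k$. By (b), the maps $a_0:e_0A\to e_1A$ and $c_0:e_1A\to e_2A$ are invertible. We have
$$(a_0^{-1}a_i)(a_0^{-1}a_j)=(c_0a_0)^{-1}c_ia_j .$$
So $u_i\mapsto a_0^{-1}a_i$ defines a homomorphism $U\to\mathrm{End}(e_0A)$, whose composite with $\rho$ is $\theta$.

Let $Z$ be the summand of $e_0A$ cut out by the first diagonal matrix unit of $\mathsf M$. Then $\rho Z=B$, and $\theta'$ factors as $U'\to\mathrm{End}(Z)\to B$. By (b) and the Claim, the second map has a section $B\to\mathrm{End}(Z)$.

**Step 4: lifting the diagonal.** The functor $A\otimes_k-$ commutes with $\rho$, so it induces $\overline{\mathcal T}_k\to\overline{\mathcal T}_A$. Right multiplication on $A$ and the section from Step 3 give an action of $A^{\mathrm{op}}\otimes B$ on $A\otimes Z$. Under $\rho$, this becomes the tautological action of the endomorphism ring of the free bimodule $A\otimes B$. Passing to sums and summands gives an additive functor $\Sigma$ from finitely generated projective $A$–$B$-bimodules to $\overline{\mathcal T}_A$, with $\rho\Sigma$ isomorphic to the inclusion.

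Let $\Delta_\gamma$ be $A$, viewed as an $A$–$B$-bimodule through the $\gamma$-th projection. The quiver has no path of length three. So the normalized bar resolution relative to the vertices is a projective resolution
$$0\to K_2\to K_1\to K_0\to\Delta_\gamma\to0 .$$
Put $Y'=\mathrm{Cone}(\Sigma K_2\to\Sigma K_1)$. The map $\Sigma K_1\to\Sigma K_0$ factors through $Y'$. Choose a factorization and put $Y=\mathrm{Cone}(Y'\to\Sigma K_0)$.

Now $\rho Y'\cong K_1/K_2$. The resulting map $K_1/K_2\to K_0$ is the inclusion, because its composite with $K_1\to K_1/K_2$ is the differential. Hence $\rho Y\cong\Delta_\gamma$. By (a), there is $Q_\gamma\in\mathcal T_A$ with $Q_\gamma P\simeq\Delta_\gamma\oplus\Delta_\gamma[1]$. Decomposing along $B=A^\Gamma$ finishes the proof. ∎

## 3. Realizing a prescribed entropy

### Machines as functors

A *stack machine* with $d$ stacks and alphabet $\Gamma$ is a finite directed graph, whose vertices are called states. Each edge is labelled by a finite sequence of operations "push $\gamma$ on stack $i$" and "pop $\gamma$ from stack $i$". A pop is possible only when $\gamma$ is on top. An edge can test top symbols by popping them and pushing them back.

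A path $p$ is *executable* if its operations can be carried out from some initial stack contents. In that case, let $o(p)$ be the number of *old pops*, meaning pops of symbols that were present initially. For any path put
$$\nu(p)=D^{\#\text{pushes}}(2/D)^{\#\text{pops}}.$$
This quantity is multiplicative under concatenation.

Over $A^{\otimes d}$, represent pushing and popping $\gamma$ on stack $i$ by $P_\gamma$ and $Q_\gamma$ in the $i$-th tensor factor. Let $F_p$ be the composite along $p$, with later operations on the left.

**Lemma 3.1.** If $p$ is not executable, then $F_p\simeq0$. Otherwise
$$\nu(p)\le|F_p|\le C^{1+o(p)}\nu(p),$$
where $C$ is independent of $p$.

*Proof.* By the Künneth formula we may take $d=1$. Repeatedly simplify adjacent pairs $Q_\gamma P_{\gamma'}$ by Theorem 2.1. A pair with $\gamma\ne\gamma'$ appears exactly when $p$ is not executable.

Otherwise, after $c$ simplifications, we reach $2^c$ shifted copies of $P_uQ_v$. Here $P_u$ is a product of some number $r$ of pushes, and $Q_v$ is a product of $o(p)$ pops. Thus
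$$|F_p|=2^cD^{r}|Q_v|=\nu(p)(D/2)^{o(p)}|Q_v|.$$
The complex $Q_v$ is non-zero, since its composite with the matching pushes is non-zero. Replacing each $Q_\gamma$ by a bounded complex of projective bimodules shows that $|Q_v|$ grows at most exponentially in $o(p)$. ∎

Given positive integer weights $w(e)$ on the edges, let $\Lambda$ be a product of copies of $A^{\otimes d}$, one for each state. Put $F=\bigoplus_eF_e^{\oplus w(e)}$, where $F_e$ maps the factor at the source of $e$ to the factor at its target. With $w$ extended multiplicatively to paths,
$$|F^n|=\sum_{p\text{ of length }n}w(p)\,|F_p|. \tag{4}$$

### A counter with prescribed mean running time

**Lemma 3.2.** Let $\bar t>7$ be lower semicomputable. There is a stack machine with a distinguished state $s$ and a distinguished stack, the *counter*, with these properties.

- Exactly one edge leaves $s$. We call it *marked*.
- The executable paths from $s$ to its first return, called *rounds*, form a sequence $r_0,r_1,\dots$.
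- The round $r_j$ replaces $1^j0$ by $0^j1$ on the counter, read from the top. It has no other old pops.
- Its length $t(j)$ satisfies $t(j)\ge j$ and $\sum_{j\ge0}2^{-j-1}t(j)=\bar t$.

*Proof.* Write $2(\bar t-7)=\sum_{i\ge0}2^{-\kappa_i}$ with a computable sequence of integers $\kappa_i\ge0$. To do so, split the increments of a strictly increasing computable dyadic approximation into powers of two.

Choose a deterministic Turing machine $\mathcal E$ with an extra stack $O$, whose height changes by at most one per step. We require that, started blank, it runs forever and is in a special *signal* state exactly at some times $j_0<j_1<\cdots$. At time $j_i$, the stack $O$ must have height $\kappa_i$. In particular $\kappa_i\le j_i$. Representing its tape by two stacks makes each step of $\mathcal E$ one edge.

Our work stacks are those of $\mathcal E$, together with $I,I',L,L'$. A round proceeds as follows. Tests are included in the edges and cost no extra time.

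1. In one step, push a fresh bottom marker on every work stack and one token on $L$. The round never looks below these markers.
2. Pop the leading $1$s of the counter, pushing a token on $I$ for each. Then replace the next $0$ by $1$. If there were $j$ leading $1$s, this takes $j+1$ steps.
3. While $I$ is non-empty, move a token from $I$ to $I'$, push $0$ on the counter, and perform one step of $\mathcal E$, all in one edge. Then take one exit step. This takes $j+1$ steps.
4. If $\mathcal E$ is not signalling, empty $I'$ and return to $s$, in $j+1$ steps.
5. If $\mathcal E$ is signalling and $O$ has height $\kappa$, pop $O$ and $I'$ together $\kappa$ times. For each remaining token of $I'$, pop it, then transfer the pile from one of $L,L'$ to the other, pushing two tokens for each token popped. Finally idle once and return to $s$. This takes $\kappa+(j-\kappa)+(2^{j-\kappa}-1)+2$ steps.

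Thus $t(j)=3j+4$, except that $t(j_i)=3j_i+4+2^{j_i-\kappa_i}$. The required sum is $7+\frac12\sum_i2^{-\kappa_i}=\bar t$. ∎

Formula (4) includes runs from corrupted configurations. A large weight on the marked edge makes their effect on the growth rate vanish.

**Proposition 3.3.** Let $\bar t$ be as above and let $K$ be a positive integer. For every sufficiently large power $M$ of $6$, there is a bimodule complex $F$ over a directed algebra with
$$h(F)=(1+K/\bar t\,)\log M .$$

*Proof.* Use the machine of Lemma 3.2. Put $w(e)=M^{1+K}/\nu(e)$ on the marked edge and $w(e)=M/\nu(e)$ elsewhere. These are integers for large $M$, since $D=3\cdot8^m$. Let $\mu(p)$ count the occurrences of the marked edge in $p$. Lemma 3.1 and (4) give
$$\sum_pM^{n+K\mu(p)}\le|F^n|\le\sum_pC^{1+o(p)}M^{n+K\mu(p)}, \tag{5}$$
where the sums run over executable paths of length $n$.

*Lower bound.* Start at $s$ with $0^\ell$ on the counter and perform $2^\ell-1$ rounds. For $j<\ell$, the round $r_j$ occurs $2^{\ell-1-j}$ times. So the path has length at most $2^\ell\bar t$. Letting $\ell\to\infty$ in (5) gives $h(F)\ge(1+K/\bar t\,)\log M$.

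*Upper bound.* Cut an executable path $p$ of length $n$ at its first and last visits to $s$. This gives an initial piece $p'$, some number $v$ of complete rounds, and a final piece $p''$. If $p$ misses $s$, take $p'=p$. Let $J$ be the largest index of a complete round, with $J=0$ if $v=0$. Put
$$x=\operatorname{length}(p')+\operatorname{length}(p'')+J.$$

The only old pops of the middle part are among the top $J+1$ digits of the counter. That part is determined by those digits and by its length. Hence $o(p)=O(x+1)$, and for given $n$ and $x$ the number of paths is at most exponential in $x+1$. So there is a constant $C_1$, independent of $n$ and $M$, such that
$$\sum_{p\text{ with given }x}C^{1+o(p)}\le C_1^{x+1}. \tag{6}$$

The complete rounds increment $v$ consecutive binary integers. The round $r_j$ occurs exactly when the integer is congruent to $2^j-1$ modulo $2^{j+1}$. It therefore occurs at least $v2^{-j-1}-1$ times.

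Fix $\ell$ and put $\bar t_\ell=\sum_{j\le\ell}2^{-j-1}t(j)$. Count the rounds of index at most $\ell$, and also one round $r_J$ if $J>\ell$. This gives
$$n\ge x+v\bar t_\ell-c_\ell,\qquad c_\ell=\ell+\sum_{j\le\ell}t(j).$$
Consequently
$$\mu(p)\le v+1\le1+(n+c_\ell)/\bar t_\ell-x/\bar t .$$
By (5) and (6),
$$|F^n|\le M^{K(1+c_\ell/\bar t_\ell)}\;M^{n(1+K/\bar t_\ell)}\sum_{x\ge0}C_1^{x+1}M^{-Kx/\bar t}.$$
The series converges once $M^{K/\bar t}>C_1$, a condition independent of $\ell$. Then $h(F)\le(1+K/\bar t_\ell)\log M$. Let $\ell\to\infty$. ∎

**Proof of Theorem A, (4)⇒(2).** The identity realizes $0$. Let $\eta>0$ be upper semicomputable, and choose an integer $b$ with $b\eta>\log6$. The number
$$\alpha=\frac{\log6}{b\eta-\log6}$$
is positive and lower semicomputable. Choose an integer $K$ with $\bar t=K\alpha>7$. Proposition 3.3, with $M=6^a$, gives $F$ with $h(F)=ab\eta$.

Put $r=ab$. On the product of $r$ copies of the category, define
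$$F'(Y_1,\dots,Y_r)=(FY_r,Y_1,\dots,Y_{r-1}).$$
Then $(F')^r=F\times\dots\times F$, so $h(F')=\eta$. ∎

## 4. The remaining implications, and undecidability

**Proof of Theorem A, (2)⇒(3)⇒(1).** Let $i$ be Orlov's embedding and $\pi$ its adjoint, so that $\pi i\simeq\mathrm{id}$. The dg functor $iF\pi$ is Fourier–Mukai. Since $(iF\pi)^n=iF^n\pi$ and $F^n=\pi(iF\pi)^ni$, it has the same entropy as $F$. The derived category of a smooth projective variety is saturated. ∎

**Proof of Theorem A, (1)⇒(4).** Non-negativity holds because $\delta$ takes integer values. By formula (1), extension of scalars preserves entropy, so assume that $k$ is algebraically closed. The same formula gives $h(F\oplus F[1])=h(F)+\log2$.

By Toën–Vaquié [TV, §2], a saturated category has the form $\mathrm{Perf}\,\Lambda$, where $\Lambda$ is a homotopy retract of a semifree dg algebra $\Lambda'$ on finitely many generators. Let $i_!$ and $r_!$ be the induction functors, with $r_!i_!\simeq\mathrm{id}$. Both send the free module to the free module, so neither increases $\delta$. It follows that
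$$F'=i_!(F\oplus F[1])r_!$$
has entropy $h(F)+\log2$ on $\mathrm{Perf}\,\Lambda'$.

The module $F'\Lambda'$ has the form $Y\oplus Y[1]$. As in fact (a) of §2, it is therefore equivalent to a finite twisted complex $X$ of free modules. Since $\Lambda'$ is cofibrant, $F'$ is represented by a dg algebra map $\Lambda'\to\mathrm{End}(X)$. These data involve only finitely many scalars. They lie in a finitely generated subfield $k_0$, in which arithmetic and equality are computable. So the twisted complex $X_n=(F')^n\Lambda'$ is computable from $n$.

The inequality $\delta(\Lambda',X_n)\le l$ says that the identity of $X_n$ factors, up to homotopy, through a twisted complex with at most $l$ terms. Fix the shifts of those terms and a bound on the word lengths of all unknown matrix entries. The condition becomes a finite polynomial system over $k_0$. Its solvability in $k$ is decidable by elimination theory.

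We can therefore enumerate all pairs $(n,l)$ with $\delta(\Lambda',X_n)\le l$. The infimum of $\frac1n\log l$ over these pairs is $h(F')$. Hence $h(F')$ is upper semicomputable, and so is $h(F)$. ∎

**Proof of Theorem B.** Hooper [Ho] proved that it is undecidable whether a Turing machine runs forever from some configuration, where arbitrary infinite tapes are allowed. By compactness, this happens exactly when it has runs of every finite length.

Represent the tape by two stacks, and let $F$ be the functor in (4) with all weights $1$. Over a prime field, the data of Theorem 2.1 can be found by exhaustive enumeration, so the construction is effective. By Lemma 3.1, $F^n\simeq0$ exactly when there is no run of length $n$. Thus nilpotence of $F$ is undecidable. The functor $(F\oplus F)\times\mathrm{id}_{D^b(k)}$ has entropy $0$ if $F$ is nilpotent, and at least $\log2$ otherwise. This proves the first assertion.

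For the second, shift the $\Lambda$-bimodule complex $F$ into degrees $0,\dots,\ell$. Let $C$ be the directed algebra whose modules are complexes of vector spaces in those degrees. Then $F$ is an ordinary $(C\otimes\Lambda)$–$\Lambda$-bimodule $F^\flat$. The simple right $C$-module $S$ at $\ell$ has projective resolution $e_0C\to\dots\to e_\ell C$. Hence
$$(S\otimes\Lambda)\otimes^L_{C\otimes\Lambda}F^\flat\simeq F[\ell].$$
So the ordinary bimodule $N=F^\flat\oplus(S\otimes\Lambda)$ over $\Lambda_1=\Lambda\times(C\otimes\Lambda)$ has a vanishing derived tensor power exactly when $F$ does.

Apply (2) to $\Lambda_1\ltimes N$, with $Y=Y'=\Lambda_1/\mathrm{rad}\,\Lambda_1$. Each summand has finite-dimensional cohomology. The $r$-th summand vanishes exactly when $N^r$ does, since the simple modules generate $D^b(\Lambda_1)$. Therefore $\Lambda_1\ltimes N$ has finite global dimension exactly when $F$ is nilpotent. ∎

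## 5. A Poincaré series

From now on $\operatorname{char}k=0$. Put
$$\mathfrak g=\mathfrak{sl}_3,\qquad V_1=\mathfrak g^*,\qquad V_2=\big(\ker([\,,]:\textstyle\bigwedge^2\mathfrak g\to\mathfrak g)\big)^* .$$
The spaces $V_1$ and $V_2$ have dimensions $8$ and $20$. Let $H_0=V_1\oplus V_2$ be the non-unital algebra whose only product is the natural surjection $\bigwedge^2V_1\to V_2$.

Let $H=H_0\ltimes H_0^*$, graded by
$$H^3=V_1\oplus V_2^*,\qquad H^6=V_2\oplus V_1^* .$$
This algebra is graded-commutative. Evaluation gives a non-degenerate symmetric form on it with $\langle ab,c\rangle=\langle a,bc\rangle$.

Define $\Omega=k\oplus Ht\oplus Ht^2\oplus kt^3$, where the exponent of $t$ records a *weight*, by
$$(at)(bt)=ab\,t^2,\qquad(at)(bt^2)=(at^2)(bt)=\langle a,b\rangle t^3 .$$
It is associative and supercommutative, with parity inherited from $H$ and with $t^3$ odd.

For a connected weight-graded algebra $S$ and a graded module $Y$, write
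$$\mathsf P_S^Y(z)=\sum_{i,l}\dim\mathrm{Tor}^S_i(k,Y)_l\,z^l,\qquad\mathsf P_S=\mathsf P^k_S .$$

**Proposition 5.1.** $\mathsf P_\Omega(z)=1/\Theta(z)$.

*Proof.* Consider the subalgebras
$$R=k\oplus V_1t\oplus V_2t^2,\qquad R'=k\oplus H_0t\oplus H_0t^2 .$$
We have $R'=R\ltimes(V_2t\oplus V_1t^2)$, where the second summand is a trivial module. We also have $\Omega=R'\ltimes I$, where $I=H_0^*t\oplus H_0^*t^2\oplus kt^3$.

**Step 1: trivial extensions.** Suppose $S$ is supercommutative and $N$ is a symmetric bimodule in positive weights. A minimal free resolution shows that $N\otimes_S^Lk$ is a sum of shifts of the module $k$. So (2) gives Gulliksen's formula $\mathsf P_{S\ltimes N}=\mathsf P_S/(1-\mathsf P_S^N)$. In particular,
$$\frac1{\mathsf P_{R'}}=\frac1{\mathsf P_R}-20z-8z^2,\qquad\frac1{\mathsf P_\Omega}=\frac{1-\mathsf P^I_{R'}}{\mathsf P_{R'}}. \tag{7}$$

**Step 2: the quadratic dual.** The subalgebra of $E=\mathrm{Ext}_R(k,k)$ generated by $\mathrm{Ext}^1=\mathfrak g$ is the quadratic dual $\mathcal U=T(\mathfrak g)/(V_2^*)$ [Lö].

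The Lie algebra $\mathfrak n=\bigoplus_{l\ge1}\mathfrak g\,y^l$ is generated in degree one. By the Garland–Lepowsky theorem [GL], $H_2(\mathfrak n)$ is concentrated in degree two. (Its components correspond to the affine Weyl group elements $s_0s_1$ and $s_0s_2$, with weights $2\alpha_0+\alpha_1$ and $2\alpha_0+\alpha_2$.) So $\mathfrak n$ has quadratic relations and $\mathcal U=U(\mathfrak n)$. By the Poincaré–Birkhoff–Witt theorem, its Hilbert series is
$$\mathcal U(z)=\prod_{l\ge1}(1-z^l)^{-8}.$$

Since $R$ is a retract of $R'$, the algebra $\mathcal U$ also embeds in $E'=\mathrm{Ext}_{R'}(k,k)$. Both $E$ and $E'$ are connected Hopf superalgebras, with coproduct dual to the shuffle product, and $\mathrm{Ext}^1$ is primitive. They are therefore free over the Hopf subalgebra $\mathcal U$ [MM, Theorem 4.4].

We use two mutually transposed complexes:
$$\mathcal U\otimes V_2^*\to\mathcal U\otimes V_1^*\to\mathcal U, \tag{8}$$
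$$\mathcal U\to\mathcal U\otimes V_1\to\mathcal U\otimes V_2. \tag{9}$$
Complex (8) begins the minimal resolution of $k$. It is exact in the middle and has cokernel $k$.

We claim that (9) has cohomology only at its right end. Its first map, $b\mapsto(x\mapsto bx)$, is injective because $\mathcal U$ is a domain. Let $c:\mathfrak g\to\mathcal U$ lie in the kernel of the second map. If $x,x'\in\mathfrak g$ are independent and commute, then $c(x)x'=c(x')x$. As $\mathcal U$ is free over $k[x,x']$, we get $c(x)=bx$ and $c(x')=bx'$ for a unique $b$.

Consecutive elementary matrices in the list $E_{12},E_{13},E_{23},E_{21},E_{31},E_{32}$ commute. Also $\mathrm{diag}(1,1,-2)$ commutes with $E_{12}$, and $\mathrm{diag}(-2,1,1)$ commutes with $E_{23}$. So a single $b$ works on a basis of $\mathfrak g$, which proves the claim.

**Step 3: Löfwall's formula.** Suppose an $R$-module $Y$ has a filtration with trivial layers $Y_0,Y_1,Y_2$, from top to bottom. There is a weight-preserving spectral sequence converging to $\mathrm{Ext}_R(Y,k)$, with first page
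$$E\otimes Y_2^*\to E\otimes Y_1^*\to E\otimes Y_0^* .$$
The maps are Yoneda products with the extension classes of adjacent layers. The only later differential goes from the left end to the right end. The same holds over $R'$.

For $Y=R$, filtered by weight, this page is $E\otimes_{\mathcal U}(8)$. Put $G(z)=\mathsf P_R(z)/\mathcal U(z)$. The three terms of the second page have series
$$G(z)\big(\mathcal U(z)(1-8z+20z^2)-1\big),\qquad0,\qquad G(z).$$
The limit is $k$, in weight zero. So the first series equals $G(z)-1$. Rearranging gives
$$1/\mathsf P_R=2/\mathcal U(z)-(1-8z+20z^2). \tag{10}$$

**Step 4: the module $I$.** Filter $I$ over $R'$ with layers
$$Y_0=V_2^*t,\qquad Y_1=V_1^*t^2\oplus Y_1',\qquad Y_2=kt^3,\qquad\text{where }Y_1'=V_1^*t\oplus V_2^*t^2 .$$
The augmentation ideal maps $I$ into $V_1^*t^2\oplus kt^3$. So $E'\otimes(Y_1')^*$, placed in the middle, is a subcomplex of the first page. The quotient is $E'\otimes_{\mathcal U}(9)$, with generators in weights $3,2,1$.

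By Step 2, the terms of the second page have series
$$0,\qquad\mathsf P_{R'}\cdot(8z+20z^2),\qquad\mathsf P_{R'}\cdot(20z-8z^2+z^3).$$
No further differential is possible. Hence $\mathsf P^I_{R'}/\mathsf P_{R'}=28z+12z^2+z^3$. Substituting this and (10) into (7) gives $1/\mathsf P_\Omega=\Theta$. ∎

**Lemma 5.2.** The series $\mathsf P_\Omega$ has radius of convergence $q$, and $q$ is transcendental.

*Proof.* The coefficients of $\mathsf P_\Omega$ are non-negative. By Pringsheim's theorem, its radius is the first positive singularity of $1/\Theta$, which is $q$.

Nesterenko [Ne] proved that, for $0<|q|<1$, at least three of $q,E_2(q),E_4(q),E_6(q)$ are algebraically independent, where the $E_{2i}$ are the Eisenstein series. If $q$ were algebraic, then
$$q\prod_{l\geq 1}(1-q^l)^{24}=\frac{E_4(q)^3-E_6(q)^2}{1728}$$
would be transcendental. But $\Theta(q)=0$ would make it algebraic. ∎

## 6. Three twists

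Let $\mathcal A$ be the linear category with objects $1,2,3$, with $\mathcal A(i,i)=k$, with $\mathcal A(i,j)=H$ for $i<j$, and with no other morphisms. Composition is the product of $H$. Grade it either as $H$ is graded, or entirely in degree zero.

Let $n\ge21$ be divisible by $3$. Call objects $S_1,S_2,S_3$ of a pretriangulated $A_\infty$-category a *model triple* if their cohomology category is $\mathcal A\ltimes\mathcal A^*[-n]$. Write
$$T_iY=\mathrm{Cone}(\hom(S_i,Y)\otimes S_i\to Y).$$

**Proposition 6.1.** Let $S_1,S_2,S_3$ be a model triple in a category with split-generator $G$. Suppose each $\mathrm{Hom}^*(S_i,G)$ is finite-dimensional. Then $\Phi=T_1T_2T_3$ has entropy $-3\log q$.

*Proof.* **Formality.** Take a strictly unital minimal model of the triple. All degrees are divisible by $3$, and $\mu^r$ has degree $2-r$. So a non-zero higher product has $r\ge5$ inputs, none of them an identity.

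Suppose $p$ inputs lie in $\mathcal A^*[-n]$. At most two non-identity inputs from $\mathcal A$ can be consecutive, so $r\le3p+2$. The output has degree at least
$$p(n-6)+2-r\ge p(n-9).$$
If $p\ge2$, this exceeds $n$, so the output vanishes. If $p=1$, the inputs follow the path $1,2,3,1,2,3$. The output then lies in $\mathcal A(1,3)$, which vanishes above degree $6<n-9$. So all higher products vanish.

**The bar complex.** Extend the indices of $S_i$ and $T_i$ periodically to $\mathbb Z$, and identify $H^*$ with $H$ using the form. Then $\mathrm{Hom}^*(S_a,S_b)=H$ for $a\not\equiv b \pmod 3$. For $a\equiv b$ it is spanned by the identity and a top class.

By invariance of the form, composition $S_a\to S_{a+1}\to S_{a+2}$ is the product of $H$. Composition $S_a\to S_b\to S_a$, for $a\not\equiv b$, is the pairing times the top class. All other products not involving identities vanish. Thus, for $a<b$, we can identify $\mathrm{Hom}^*(S_a,S_b)$ with the weight $b-a$ part of $\Omega[u]$, compatibly with composition. Here $u$ is a central variable of weight $3$ that represents the identity $S_a\to S_{a+3}$.

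Put $Y_{i,l}=T_{i+1}\cdots T_{i+l-1}S_{i+l}$ for $l\ge1$. Expanding the cones expresses $\hom(S_i,Y_{i,l})$ as
$$\bigoplus_{i=i_0<\dots<i_r=i+l}\mathrm{Hom}^*(S_{i_{r-1}},S_{i_r})\otimes\dots\otimes\mathrm{Hom}^*(S_{i_0},S_{i_1})[r-1],$$
with differential composing adjacent factors. After forgetting degrees and rescaling tensors by signs, this is the weight $l$ part of the reduced bar complex of $\Omega[u]$. So $b_l=\dim\mathrm{Hom}^*(S_i,Y_{i,l})$ is independent of $i$, and
$$1+\sum_{l\ge1}b_lz^l=\mathsf P_{\Omega[u]}(z)=\frac{1+z^3}{\Theta(z)}. \tag{11}$$
By Lemma 5.2, $\limsup\frac1l\log b_l=-\log q$.

**Upper bound.** Since $Y_{i,l}=T_{i+1}Y_{i+1,l-1}$, the object $Y_{i,l}$ is built from $1+b_1+\dots+b_{l-1}$ shifts of the $S_j$. Moreover,
$$T_1\cdots T_lG\cong\mathrm{Cone}\big(\mathrm{Hom}^*(S_l,G)\otimes Y_{0,l}\to T_1\cdots T_{l-1}G\big).$$
Hence $\delta(G,\Phi^mG)\le Cm(1+b_1+\dots+b_{3m})$ for a constant $C$. This gives $h(\Phi)\le-3\log q$.

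**Lower bound.** For $s=1,2,3$ we have $Y_{0,3m+s}=\Phi^mY_{0,s}$. Therefore
$$b_{3m+s}\le\dim\mathrm{Hom}^*(S_0,G)\cdot\delta(G,\Phi^mG)\cdot\delta(G,Y_{0,s}).$$
This gives $h(\Phi)\ge-3\log q$. ∎

It remains to realize model triples geometrically.

**Proof of Theorem C(1).** Take $n=21$.

*Topology.* Choose bases of $H^3$ and $H^6$ with integer structure constants. Attach 28 six-cells to a wedge of 28 three-spheres along the corresponding combinations of Whitehead products. The resulting complex has reduced cohomology ring $H$.

Embed a six-dimensional simplicial model of it in $S^n$ and take a smooth regular neighbourhood. Remove a small open ball from its interior, and call the result $O$. Let $\partial_-O$ be the boundary of that ball and $\partial_+O$ the rest of $\partial O$. By excision,
$$H^*(O,\partial_-O)\cong H$$
as algebras. Put $O'=S^n\setminus\operatorname{int}O$. By general position, $O$, $\partial_\pm O$ and both components of $O'$ are 2-connected.

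*The Weinstein manifold.* Add the ends $\partial O\times[1,\infty)_s$ to obtain $\widehat O$. Give $T^*\widehat O$ its standard Weinstein structure, whose Liouville form over the ends is
$$\lambda_{T^*\partial O}+\tfrac12(\sigma\,ds-s\,d\sigma).$$
Choose $f:\widehat O\to\mathbb R$ equal to $\pm s^2$ on the end at $\partial_\pm O$. For small $\varepsilon>0$ and $j=1,2,3$, let $L_j$ be the graph of $j\varepsilon\,df$. Over each end, $L_j$ is the product of a zero section with a ray, and the three rays have different slopes. So in a large Weinstein domain $W_0\subset T^*\widehat O$, the $L_j$ have disjoint Legendrian boundaries, each a copy of $\partial O$.

Attach a copy of $T^*O'$ along each of these boundaries. Concretely, take a handle decomposition of $O'$ relative to $\partial O$, attach the corresponding Weinstein handles, and extend the Lagrangian through them; see [EGL, §2]. Let $W$ be the completion.

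It contains Lagrangian spheres $S_j=(L_j\cap W_0)\cup O'\cong S^n$, and the Liouville form vanishes on their parts outside $W_0$. Up to homotopy, $W$ is $O$ with three copies of $O'$ attached along $\partial O$. It is 2-connected by van Kampen and Mayer–Vietoris. Hence its Fukaya category is $\mathbb Z$-graded, and the $S_j$ are exact, graded and spin.

*Floer cohomology.* Perturb the $L_j$ inside $W_0$ to be transverse. By the integrated maximum principle [AS, Lemma 7.2], holomorphic strips and triangles with corners at their intersection points stay in $W_0$.

There, Floer theory of exact graphs is Morse theory, and the triangle product is the cup product ([FO]; see [Ab] for manifolds with boundary). Grade the $L_j$ as graphs. For $i<j$, the relevant difference of functions is a positive multiple of $f$ on the ends. Therefore
$$HF^*(S_i,S_j)\cong H^*(\widehat O,\{f\ll0\})\cong H,$$
compatibly with products. (With the opposite sign convention for graphs, replace $f$ by $-f$.) Thus the directed cohomology category is $\mathcal A$.

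We also have $HF^*(S_i,S_i)=H^*(S^n)$. Poincaré duality in Floer cohomology gives a non-degenerate graded-symmetric trace of degree $-n$ [Se]. As $n$ is odd, the trace is symmetric. It identifies the remaining morphisms, which lie in degrees at least $n-6$, with the bimodule $\mathcal A^*[-n]$. Their products vanish for degree reasons. So the $S_j$ form a model triple.

*Entropy.* The wrapped Fukaya category is generated by the sum $G$ of finitely many cocores [CDGG]. Each $\mathrm{Hom}^*(S_i,G)$ is finite-dimensional, since $S_i$ is compact. Seidel's exact triangle identifies $\tau_{S_i}(L)$ with $T_iL$ for every Lagrangian object $L$; see [Se], and [BCJKL, §5] for its use in the wrapped category.

Hence $\phi=\tau_{S_1}\tau_{S_2}\tau_{S_3}$ satisfies $\phi^mG\cong\Phi^mG$ for all $m$. By Proposition 6.1, its entropy is $-3\log q$. ∎

In this example (11) is an exact formula for the ranks $b_l=\dim HF^*(S_3,\tau_{S_1}\cdots\tau_{S_{l-1}}S_l)$.

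**Proof of Theorem C(2).** Put $\mathcal A$ in degree zero. Orlov's theorem gives a smooth projective rational variety $Y$ and a strong exceptional collection $\mathcal E_1,\mathcal E_2,\mathcal E_3$ on it with endomorphism category $\mathcal A$. Multiplying $Y$ by a projective space, arrange that $n=\dim Y+1$ is at least 21 and divisible by 3.

Let $Z=\mathbb P(\mathcal O_Y\oplus\omega_Y)$. Let $\iota:Y\to Z$ be the zero section of the open Calabi–Yau subvariety $\mathrm{Tot}(\omega_Y)$, and put $S_i=\iota_*\mathcal E_i$. The Koszul resolution and Serre duality give
$$\mathrm{Hom}^*(S_i,S_j)\cong\mathrm{Hom}^*(\mathcal E_i,\mathcal E_j)\oplus\mathrm{Hom}^{*-1}(\mathcal E_i,\mathcal E_j\otimes\omega_Y)\cong\mathcal A(i,j)\oplus\mathcal A(j,i)^*[-n].$$
Serre duality on $\mathrm{Tot}(\omega_Y)$ identifies the degree $n$ part with the dual bimodule. So the $S_i$ form a model triple.

They are spherical, since $\omega_Z|_Y$ is trivial. The $T_i$ are therefore autoequivalences of $D^b(Z)$ [ST], and Proposition 6.1 applies. ∎
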